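\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm,mathrsfs,hyperref}

\theoremstyle{plain}
\newtheorem{thm}[subsubsection]{Theorem}
\newtheorem{lem}[subsubsection]{Lemma}
\newtheorem{prop}[subsubsection]{Proposition}
\theoremstyle{remark}
\newtheorem{rem}[subsubsection]{Remark}

\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\F}{\mathbb F}
\newcommand{\A}{\mathbb A}
\newcommand{\Qp}{{\mathbb Q_p}}
\newcommand{\Ql}{{\mathbb Q_l}}
\newcommand{\Cp}{{\mathbb C_p}}
\newcommand{\Qb}{\overline{\mathbb Q}}
\newcommand{\Qpb}{\overline{\mathbb Q}_p}
\newcommand{\Fpb}{\overline{\mathbb F}_p}
\newcommand{\cO}{\mathcal O}
\newcommand{\cF}{\mathcal F}
\newcommand{\sS}{\mathscr S}
\newcommand{\Sh}{\mathrm{Sh}}
\newcommand{\ad}{\mathrm{ad}}
\newcommand{\cris}{\mathrm{cris}}
\newcommand{\dR}{\mathrm{dR}}
\newcommand{\Fil}{\mathrm{Fil}}
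\DeclareMathOperator{\Lie}{Lie}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Cent}{Cent}
\DeclareMathOperator{\Res}{Res}

\begin{document}

\title{The $p$-adic closure of the special points of a Shimura variety}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
The special points of a Shimura variety are dense in the complex topology, but not in the $p$-adic one. For the modular curve, their $p$-adic limits are understood through the work of Coleman--McMurdy and of Herrero--Menares--Rivera-Letelier. We determine these limits for all Shimura varieties of abelian type, at every prime. They are exactly the points defined over a finite extension of $\Qp$ whose $p$-adic monodromy group is a torus up to finite index. We show that these points form a $\Qp$-analytic manifold, and we compute its dimension at each point. As applications, we prove that a CM abelian variety is $p$-adically isolated among CM points if and only if its reduction has no new endomorphisms, and that in positive dimension the set of special points is never closed.
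\end{abstract}

\tableofcontents

\section{Introduction}

One of the first facts about Shimura varieties is that their special points are dense in the complex topology. The $p$-adic picture is very different: by the work of Maulik and Poonen \cite{MP}, the CM points of the Siegel moduli space are nowhere dense over $\Cp$. This leaves the problem of finding their closure. In other words, which points are $p$-adic limits of special points, and which special points are isolated?

The answer is known for the $j$-line. Say that an elliptic curve over $\Qpb$ with supersingular reduction has \emph{formal CM} if its formal group has endomorphisms other than those in $\Z_p$. Coleman and McMurdy \cite[Thm.~4.1]{CM} approximated certain curves with formal CM by CM curves. Herrero, Menares and Rivera-Letelier \cite[\S1.1]{HMR}, as part of a much finer equidistribution theorem, proved that every curve with formal CM is such a limit, and that a CM curve is isolated exactly when it has ordinary reduction. Disegni \cite{Di} studied related limits in the Berkovich spaces of Shimura curves. In higher dimension, the theorems of Habegger \cite{Ha} on powers of the modular curve and of Qiu \cite{Qi} on Siegel spaces imply that \emph{ordinary} CM points do not accumulate. Habegger also showed that the word ``ordinary'' cannot be removed; see \cite{Vo} for a survey. We know of no earlier description of the closure, even for the Siegel threefold.

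Here we solve the problem for Shimura varieties of abelian type. Let $(G,X)$ be a Shimura datum with reflex field $E$, and $K\subset G(\A_f)$ a neat compact open subgroup. We fix a prime $p$ and an embedding $\Qb\hookrightarrow\Qpb$, which determines a place $v$ of $E$, and we put $S=\Sh_K(G,X)\otimes_EE_v$. A point $[h,a]$ is \emph{special} if $h$ factors through a $\Q$-torus of $G$. Special points lie in $S(\Qb)$, and we regard them as points of $S(\Cp)$.

Let $x\in S(F)$, where $F$ is a finite extension of $E_v$. For each prime $l$, the tower of Shimura varieties above $x$ gives a representation
\[\rho_{x,l}:\Gamma_F\longrightarrow G^{\ad}(\Ql),\]
well defined up to conjugation. Let $h_l(x)$ be the dimension of the space of vectors in $\Lie G^{\ad}_{\Ql}$ that are fixed by some open subgroup of $\Gamma_F$. We call a point $x\in S(\Cp)$ \emph{toral} if it lies in $S(\Qpb)$ and $\rho_{x,p}$ maps some open subgroup into a torus. For a Siegel space, this says that the abelian variety has potentially good reduction and that its $p$-divisible group has complex multiplication over a finite extension.

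\begin{thm}\label{thm:closure}
Let $(G,X)$ be of abelian type. The closure in $S(\Cp)$ of the set of special points is the set of toral points.
\end{thm}

Thus a limit of special points is algebraic over $\Qp$, and it is recognized by its local Galois representation alone. Our second theorem describes the closure near each of its points.

\begin{thm}\label{thm:structure}
Let $(G,X)$ be of abelian type and let $x$ be a toral point.

(1) There are a neighbourhood $\Omega$ of $x$ in $S(\Cp)$ and a finite extension $F$ of $E_v$ such that the toral points of $\Omega$ form a $\Qp$-analytic submanifold of $S(F)$. Its dimension is
\[e(x)=h_l(x)-h_p(x),\]
where $l$ is any prime different from $p$.

(2) Suppose that $x=[h,a]$ is special. Let $T$ be a maximal $\Q$-torus of $G$ through which $h$ factors, $\mu=\mu_h$ the Hodge cocharacter, and $\bar\mu\in X_\ast(T)_\Q$ the average of its $\Gamma_{\Qp}$-conjugates. Then $e(x)$ is the number of roots $\alpha$ of $(G,T)$ such that
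\[\langle\tau\alpha,\bar\mu\rangle=0\ \text{ for all }\tau\in\Gamma_\Q,\qquad \langle\tau\alpha,\mu\rangle\neq0\ \text{ for some }\tau\in\Gamma_{\Qp}.\]
In particular, $x$ is isolated among the special points if and only if there is no such root.

(3) If $(G,X)$ is of Hodge type, $\Omega$ can be chosen so that the closure of the Hecke orbit of any toral point of $\Omega$ contains all toral points of $\Omega$.
\end{thm}

These theorems are proved in Subsections \ref{subsec:proofs} and \ref{subsec:roots}. They have the following consequences, which are proved in Subsection \ref{subsec:applications}.

\begin{thm}\label{thm:applications}
(1) Let $(G,X)$ be of abelian type, with $\dim X>0$. Every geometric component of $S$ contains a limit of special points which lies on no proper closed $\Qb$-subvariety of that component. In particular, the set of special points is not closed.

(2) Let $S$ be a Siegel space of genus $g$. A CM point, with abelian variety $A$ over $\Qb$ and reduction $A_0$ over $\Fpb$, is isolated among the CM points if and only if $\End^0(A)=\End^0(A_0)$. The largest value of $e(x)$ at a toral point of $S$ is $2g^2$.

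(3) Let $S$ be the Siegel space of genus $g$ with full level $p+1$. The $\Q_{p^2}$-rational CM points are dense in a non-empty open subset of $S(\Q_{p^2})$.
\end{thm}

Let us comment on the hypotheses and on the method. Nothing is assumed about $p$, about $G_{\Qp}$, or about the level at $p$. We use only that $(G,X)$ has the same adjoint datum as a datum of Hodge type. We prove nothing for the remaining Shimura varieties, and we do not address equidistribution.

The deep input is the generalization of Tate's isogeny theorem by Kisin, Madapusi Pera and Shin \cite{KMS}. It concerns a reductive $\Q$-group $I$ attached to a point in characteristic $p$. Among the lifts of that point, the special ones are those whose Hodge filtration is fixed by a maximal torus of $I$. This idea comes from the CM lifting theorems of Zink \cite{Zi} and Kisin \cite{Ki}. We show that the toral lifts correspond in the same way to maximal tori of $I_{\Qp}$, and we approximate these by rational tori, following Harder \cite{Hr}. For the converse, the toral filtrations form finitely many orbits under $I(\Qp)$. Finiteness statements of this kind appear in \cite[\S3]{KLSS} and \cite[\S5]{HK}. The orbits need not be closed in the flag variety, and the point is to show that no filtration on their boundary comes from the Shimura variety.

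In Section 2 we reduce to the Hodge type case and recall the crystalline period map. Section 3 constructs special points near a toral point. Section 4 shows that the toral points form a closed set and describes it locally. Section 5 contains the count of roots and the applications.

\medskip
\noindent\textbf{Notations.}
We regard $\Qb$ as a subfield of both $\C$ and $\Qpb$, and choose an embedding $\Qpb\hookrightarrow\C$ that is the identity on $\Qb$. We write $\Gamma_k$ for the absolute Galois group of $k$, so that $\Gamma_{\Qp}\subset\Gamma_\Q$. Finite extensions $F$ of $\Qp$ are taken inside $\Qpb$, and $F_0$ is the maximal unramified subfield of $F$. The valuation $v_p$ satisfies $v_p(p)=1$. We use homology rather than cohomology. Thus $\mu_h$ has weight $0$ on $\Fil^0$ of the homology of an abelian variety and weight $1$ on the quotient.

\section{Isogeny groups and period maps}

\subsection{Reduction to the Hodge type case}

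Consider the following two kinds of maps between Shimura varieties of neat level: the maps $\Sh_K(G,X)\to\Sh_{K'}(G,X)$ given by $[h,a]\mapsto[h,ag]$, where $g^{-1}Kg\subset K'$; and the maps $\Sh_K(G,X)\to\Sh_{K'}(G^{\ad},X^{\ad})$.

\begin{lem}\label{lem:reduction}
Let $(G_1,X_1)$ have the same adjoint datum as $(G,X)$, and let $K_1$ be neat. If Theorem \ref{thm:closure} and Theorem \ref{thm:structure} (1), (2) hold for $\Sh_{K_1}(G_1,X_1)$, then they hold for $\Sh_K(G,X)$. For a fixed datum, the truth of Theorem \ref{thm:structure} (3) does not depend on the level.
\end{lem}

\begin{proof}
A map $f$ of either kind is finite \'etale and defined over a number field \cite{De}. So it is a local homeomorphism on $\Cp$-points, and $x$ is algebraic over $\Qp$ if and only if $f(x)$ is. Near such a point, $f$ is an analytic isomorphism defined over a finite extension of $\Qp$. The point $x$ is special if and only if $f(x)$ is. Since $f$ extends to the towers, $\rho_{x,l}$ and $\rho_{f(x),l}$ are conjugate on an open subgroup. The count of roots depends only on the image of $(T,\mu)$ in $G^{\ad}$, up to $G^{\ad}(\Q)$-conjugacy. Hence each assertion holds at $x$ if and only if it holds at $f(x)$.

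Maps of the first kind are surjective and respect Hecke orbits. The image of a map of the second kind is a union of geometric components, and $G^{\ad}(\A_f)$ permutes the components of the adjoint tower transitively. Therefore every $\Cp$-point of $\Sh_K(G,X)$ is joined to a point of $\Sh_{K_1}(G_1,X_1)$ by a finite chain of such maps, taken in either direction.
\end{proof}

From now until Subsection \ref{subsec:roots}, inclusive, we assume that $(G,X)$ is of Hodge type, and we are free to choose the level.

\subsection{Integral models and tensors}

We follow \cite[\S1.3]{KMS}. Choose a symplectic embedding $G\subset\mathrm{GSp}(V)$, and tensors $(s_\beta)$ whose pointwise stabilizer is $G$. By Zarhin's trick we may assume that $V$ is given with a lattice that is self-dual at $p$. Take $K=K_pK^p$, where $K_p$ is the stabilizer of this lattice and $K^p$ is sufficiently small. There is a finite unramified map from $S$ to a Siegel space with hyperspecial level at $p$. Let $\sS$ be the normalization in $S$ of the smooth $\cO_{E_v}$-model of that Siegel space. It carries an abelian scheme $A$. A point $x\in S(F)$ extends to $\sS(\cO_F)$ exactly when $A_x$ has good reduction.

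The $s_\beta$ give Galois-invariant tensors $s_{\beta,l,x}$ on $V_l(A_x)$ and tensors $s_{\beta,\dR,x}$ on $H_1^{\dR}(A_x/F)$. Over $\C$, they correspond to the $s_\beta$ under the comparison with Betti homology. The Galois action on $V_l(A_x)$ is therefore a homomorphism $\tilde\rho_{x,l}:\Gamma_F\to G(\Ql)$, and it lifts $\rho_{x,l}$. The inverse image in $G$ of a maximal torus of $G^{\ad}$ is a maximal torus, so $\tilde\rho_{x,p}$ may be used in place of $\rho_{x,p}$ in the definition of a toral point.

For $x_0\in\sS(\Fpb)$, the \emph{tube} of $x_0$ is the set of points of $\sS(\cO_{\Cp})$ that reduce to $x_0$.

\begin{lem}\label{lem:good}
Every union of tubes is open and closed in $S(\Cp)$. Every special point and every toral point lies in a tube.
\end{lem}

\begin{proof}
The reduction map of a projective compactification of $\sS$ is locally constant. This gives the first statement. CM abelian varieties have potentially good reduction \cite{ST}, which settles the case of special points.

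Let $x\in S(F)$ be toral. After enlarging $F$, the variety $A_x$ is semistable and $\Gamma_F$ acts on $V_p(A_x)$ through a torus. The image of $\Gamma_F$ then generates a product of fields $\prod_j E_j$, and $V_p(A_x)$ is a direct sum of Galois-stable subspaces, each of dimension one over some $E_j$. The semistable module of such a summand is free of rank one over the reduced ring $E_j\otimes_{\Qp}F_0$. Its monodromy operator is linear and nilpotent, hence zero. So $V_p(A_x)$ is crystalline, and $A_x$ has good reduction by the criterion of Coleman and Iovita \cite{CI}.
\end{proof}

It therefore suffices to work in one tube. We fix $x_0\in\sS(\F_q)$, where $q=p^r$, with abelian variety $A_0$ and Frobenius endomorphism $\gamma$. Recall that $\gamma$ is semisimple \cite{Ta}. Enlarging $q$, we assume that the eigenvalues of $\gamma$ generate a torsion-free subgroup of $\Qb^\times$. The Zariski closure of $\gamma^{m\Z}$ is then a torus that does not depend on $m\geq1$, and all geometric endomorphisms of $A_0$ are defined over $\F_q$.

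Put $L=W(\F_q)[1/p]$ and $F_1=LE_v$. The tube of $x_0$ is the set of $\Cp$-points of an open rigid analytic subspace $U$ of $S_{F_1}^{\mathrm{an}}$. Below, $F$ always denotes a finite extension of $F_1$. Let $(D,\varphi)$ be the isocrystal over $L$ dual to $H^1_{\cris}(A_0)[1/p]$. The endomorphism $\gamma$ acts on it as $\varphi^{-r}$. For $x\in U(F)$ there are canonical isomorphisms
\begin{equation}\label{eq:comparison}
D_{\cris}(V_p(A_x))\cong D\otimes_LF_0,\qquad D\otimes_LF\cong H_1^{\dR}(A_x/F).
\end{equation}
We use the following known results.

\begin{thm}\label{thm:input}
(1) \textup{(\cite[\S1.3]{KMS}, building on \cite{Bl})} There are $\varphi$-invariant tensors $s_{\beta,\cris}$ on $D$ which, for every $x\in U(F)$, correspond under \eqref{eq:comparison} to $s_{\beta,p,x}$ and to $s_{\beta,\dR,x}$. For $l\neq p$, the $s_{\beta,l,x}$ specialize to tensors $s_{\beta,l}$ on $V_l(A_0)$ that do not depend on $x$.

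(2) \textup{(\cite[Thm.~6.4.1]{KMS})} Let $I$ be the $\Q$-group of self-quasi-isogenies of $A_0$ that fix all $s_{\beta,l}$ and $s_{\beta,\cris}$. Then $I_{\Qp}$ is the group of automorphisms of $(D,\varphi,(s_{\beta,\cris}))$. For $l\neq p$, $I_{\Ql}$ is the group of automorphisms of $(V_l(A_0),\gamma,(s_{\beta,l}))$.

(3) \textup{(\cite[Thm.~3.15]{BO})} Let $x,y\in U(F)$. An element of $\End^0(A_0)$ lifts to $\Hom(A_x,A_y)\otimes\Q$ if and only if, acting on $D\otimes_LF$, it maps the Hodge filtration of $A_x$ into that of $A_y$.
\end{thm}

Let $G_D\subset\mathrm{GL}(D)$ be the stabilizer of the $s_{\beta,\cris}$. By (1), it is an inner form of $G_L$. It contains $\gamma$. Conjugation by $\varphi$ is a descent datum from $L$ to $\Qp$ on the centralizer of $\gamma$, because $\varphi^r=\gamma^{-1}$. Thus (2) gives
\begin{equation}\label{eq:centralizer}
I\otimes_\Q L=\Cent_{G_D}(\gamma).
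\end{equation}
The right side is the centralizer of a torus. Hence $I$ is connected and reductive, of the same rank as $G$, and $\gamma$ is a central element of $I(\Q)$.

\subsection{The period map}

Let $\cF$ be the variety of subspaces of $D$ that are the weight $0$ part of a cocharacter of $G_D$ in the conjugacy class of $\mu_h$. It is a flag variety of $G_D$, defined over $F_1$, of dimension $\dim X$.

\begin{lem}\label{lem:period}
There is an \'etale morphism $\pi:U\to\cF^{\mathrm{an}}$ over $F_1$ sending $x\in U(F)$ to the Hodge filtration $\Fil^0\subset D\otimes_LF$ of $A_x$. Consequently:

(1) If $x\in U(\Cp)$ and $\pi(x)\in\cF(\Qpb)$, then $x\in U(\Qpb)$.

(2) Each $x\in U(F)$ has a neighbourhood $\Omega$ in $U(\Cp)$ which $\pi$ maps onto a neighbourhood of $\pi(x)$ by an analytic isomorphism defined over $F$. A point $y\in\Omega$ is $F$-rational if and only if $\pi(y)$ is.
\end{lem}

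\begin{proof}
On the tube in the Siegel space, the Hodge filtration defines an \'etale map to the Lagrangian Grassmannian of $D$ \cite[Ch.~5]{RZ}. This map is defined over $L$, since the horizontal trivialization of de Rham homology on that tube is. Let $\pi$ be its composite with the unramified map from $U$. By Theorem \ref{thm:input} (1) and comparison with Betti homology, $\pi$ maps $U(\Qpb)$ into the closed subvariety $\cF$. As $U$ is reduced, $\pi$ factors through $\cF$. It is then an unramified map between smooth spaces of the same dimension, so it is \'etale. Its fibres over classical points are disjoint unions of spectra of finite extensions, which gives (1). Statement (2) is the inverse function theorem.
\end{proof}

The group $I_{\Qp}$ acts on the $\Qp$-variety $Y_F=\Res_{F/\Qp}\cF_F$. For $x\in U(F)$, let $Z_x\subset I_{\Qp}$ be the stabilizer of $\pi(x)\in Y_F(\Qp)$. It does not change when $F$ is enlarged.

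\begin{lem}\label{lem:stabilizer}
The group $Z_x$ is isomorphic to the centralizer of $\tilde\rho_{x,p}(\Gamma_F)$ in $G_{\Qp}$. For every $l\neq p$,
\[\dim I-\dim Z_x=h_l(x)-h_p(x).\]
\end{lem}

\begin{proof}
Put $m=[F_0:L]$. The group of automorphisms of $(D\otimes_LF_0,\varphi,(s_{\beta,\cris}))$ contains $I_{\Qp}$ and is a form of $\Cent_{G_D}(\gamma^m)=\Cent_{G_D}(\gamma)$. So it equals $I_{\Qp}$. Therefore $Z_x$ is the group of automorphisms of the filtered $\varphi$-module $D_{\cris}(V_p(A_x))$ that fix the tensors. On crystalline representations, $D_{\cris}$ is a fully faithful tensor functor \cite{Fo}. Together with Theorem \ref{thm:input} (1), this gives the first statement.

Let $c$ be the dimension of the centre of $G$. As $Z_x$ is independent of $F$, we get $\dim Z_x=h_p(x)+c$. For $l\neq p$, an open subgroup of $\Gamma_F$ acts on $V_l(A_x)=V_l(A_0)$ through the closure of some $\gamma^{m'\Z}$ with $m'\geq1$. So $\dim I=h_l(x)+c$ by Theorem \ref{thm:input} (2).
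\end{proof}

\section{Every toral point is a limit of special points}

\subsection{Fixed points of maximal tori}

By \eqref{eq:centralizer}, a maximal torus $T_p$ of $I_{\Qp}$ gives a maximal torus of $G_D$. It therefore has finitely many fixed points in $\cF(\Cp)$, and they all lie in $\cF(\Qpb)$. By Zariski density, a point is fixed by this torus if and only if it is fixed by $T_p(\Qp)$.

\begin{prop}\label{prop:criterion}
Let $x\in U(\Cp)$.

(1) The point $x$ is toral if and only if $\pi(x)$ is fixed by a maximal torus of $I_{\Qp}$. In that case $\tilde\rho_{x,p}(\Gamma_F)$ lies in a torus for every $F$ with $x\in U(F)$.

(2) The point $x$ is special if and only if $\pi(x)$ is fixed by a maximal torus of $I$ defined over $\Q$.

In particular, special points are toral.
\end{prop}

\begin{proof}
Each of the four conditions implies $x\in U(\Qpb)$, by Lemma \ref{lem:period} (1) and the remark above. So we may assume that $x\in U(F)$.

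(1) The point $\pi(x)$ is fixed by a maximal torus of $I_{\Qp}$ if and only if $Z_x$ has the same rank as $G$. By Lemma \ref{lem:stabilizer}, this means that $\tilde\rho_{x,p}(\Gamma_F)$ centralizes a maximal torus of $G_{\Qp}$, or equivalently that it lies in one. The first condition does not depend on $F$, and both assertions follow.

(2) Let $x=[h,a]$ be special, with $h$ factoring through a maximal $\Q$-torus $T$ of $G$. Then $T$ commutes with $h$, so it acts on $A_x$ by quasi-isogenies, after an extension of $F$. This action fixes the $s_\beta$, and hence their $l$-adic and de Rham realizations. By specialization and Theorem \ref{thm:input} (1), $T$ embeds in $I$. It is a maximal torus of $I$, as the ranks agree, and it preserves the Hodge filtration of $A_x$.

Conversely, let $T\subset I$ be a maximal $\Q$-torus fixing $\pi(x)$. Let $R\subset\End^0(A_0)$ be the $\Q$-algebra generated by $T(\Q)$. Since $T(\Q)$ is Zariski dense in $T$, the torus $T$ is an algebraic subgroup of $R^\times$. By Theorem \ref{thm:input} (3), $R$ lifts to a subalgebra of $\End^0(A_x)$, and by Theorem \ref{thm:input} (1), $T$ fixes the $s_{\beta,\dR,x}$. Write $x=[h,a]$ as a complex point, using $\Qpb\hookrightarrow\C$. Then $T$ acts faithfully on $H_1(A_x(\C),\Q)=V$, fixes the $s_\beta$, and commutes with $h$. It is thus a maximal torus of $G$, and $h$ factors through its centralizer, which is $T$. So $x$ is special.
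\end{proof}

\subsection{Approximation of maximal tori}

The next lemma goes back to Harder \cite{Hr}. We include the proof, since we need the conjugating elements to be close to $1$.

\begin{lem}\label{lem:tori}
Let $H$ be a connected reductive group over $\Q$ and $P$ a finite set of places. For $w\in P$, let $T_w$ be a maximal torus of $H_{\Q_w}$ and $N_w$ a neighbourhood of $1$ in $H(\Q_w)$. There are a maximal $\Q$-torus $T$ of $H$ and elements $u_w\in N_w$ with $T_{\Q_w}=u_wT_wu_w^{-1}$ for all $w\in P$.
\end{lem}

\begin{proof}
Choose a regular element $\xi_w\in\Lie T_w$. The map $(u,\xi)\mapsto\mathrm{Ad}(u)\xi$ from $H(\Q_w)\times\Lie T_w$ to $\Lie H_{\Q_w}$ has surjective differential at $(1,\xi_w)$. So the elements $\mathrm{Ad}(u)\xi$ with $u\in N_w$ and $\xi$ regular fill a neighbourhood of $\xi_w$. By weak approximation, some element of the $\Q$-vector space $\Lie H$ lies in all these neighbourhoods. Take $T$ to be its centralizer.
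\end{proof}

\begin{prop}\label{prop:approximation}
Every toral point $x\in U(F)$ is a limit of special points of $U(F)$.
\end{prop}

\begin{proof}
By Proposition \ref{prop:criterion} (1), $\pi(x)$ is fixed by a maximal torus $T_p$ of $I_{\Qp}$. Lemma \ref{lem:tori} gives elements $u_n\to1$ of $I(\Qp)$ such that each $u_nT_pu_n^{-1}$ is defined over $\Q$. The points $u_n\pi(x)$ lie in $\cF(F)$ and tend to $\pi(x)$. By Lemma \ref{lem:period} (2), for large $n$ there are $x_n\in U(F)$ with $\pi(x_n)=u_n\pi(x)$ and $x_n\to x$. As $u_nT_pu_n^{-1}$ fixes $\pi(x_n)$, the point $x_n$ is special by Proposition \ref{prop:criterion} (2).
\end{proof}

\begin{rem}
It follows that a point of $\sS(\Fpb)$ lifts to a special point as soon as it has a toral lift. No isogeny is needed. Such lifts are rare in general: by \cite[Thm.~1.1]{KLSS}, only finitely many supersingular abelian varieties of a given dimension have a CM lift.
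\end{rem}

\section{Every limit of toral points is toral}

\subsection{Limits of semisimple filtered modules}

Admissible filtered $\varphi$-modules over $F$ form an abelian category, equivalent to that of crystalline representations of $\Gamma_F$ \cite{Fo}. The following lemma is an analogue of the classical fact that semisimple modules have closed orbits \cite{Ar}.

\begin{lem}\label{lem:limit}
Let $(N,\varphi)$ be an isocrystal over $F_0$. Let $\Fil_n$ be filtrations of a fixed type on $N\otimes_{F_0}F$, converging to a filtration $\Fil_\infty$. Suppose that $N_n=(N,\varphi,\Fil_n)$ is admissible for $1\leq n\leq\infty$, and that the $N_n$ with $n<\infty$ are semisimple and isomorphic to each other. Then $N_\infty\cong N_1$.
\end{lem}

\begin{proof}
Write $N_1\cong\bigoplus_jM_j^{m_j}$, with the $M_j$ simple and pairwise non-isomorphic. For $n<\infty$, the space $\Hom(M_j,N_n)$ has dimension $m_j\dim_{\Qp}\End(M_j)$. It is a subspace of the finite-dimensional $\Qp$-vector space of isocrystal maps $M_j\to N$, which does not depend on $n$. Grassmannians over $\Qp$ are compact, so along a subsequence these subspaces converge to a subspace of the same dimension. Respecting the filtrations is a closed condition, so the limit lies in $\Hom(M_j,N_\infty)$. Hence $M_j$ occurs at least $m_j$ times in the socle of $N_\infty$. Thus $N_1$ embeds in $N_\infty$, and the two have the same rank.
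\end{proof}

Let $\Sigma\subset\cF(\Cp)$ be the set of points fixed by some maximal torus of $I_{\Qp}$. There are finitely many $I(\Qp)$-conjugacy classes of maximal tori in $I_{\Qp}$ \cite[\S6.4]{PR}, and each torus has finitely many fixed points. So $\Sigma$ is a finite union of $I(\Qp)$-orbits. Since $I(\Qp)\subset G_D(L)$, there is a single finite extension $F$ with $\Sigma\subset\cF(F)$.

\begin{prop}\label{prop:closed}
Let $x_n\in U(\Cp)$ be toral points converging to $x\in U(\Cp)$. Then $x$ is toral, and $\pi(x_n)\in I(\Qp)\pi(x)$ for all large $n$.
\end{prop}

\begin{proof}
The points $\pi(x_n)$ lie in $\Sigma$. Splitting the sequence into finitely many subsequences, we may assume that they lie in a single orbit $O$. It suffices to prove that $\pi(x)\in O$, for then $x$ is toral by Proposition \ref{prop:criterion} (1).

Choose $F$ with $\Sigma\subset\cF(F)$. As $F$ is complete, $\pi(x)\in\cF(F)$. By Lemma \ref{lem:period}, after enlarging $F$ and dropping finitely many terms, $x$ and all $x_n$ lie in $U(F)$.

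For $y\in U(F)$, let $\mathfrak g_y$ be $\Lie G_{\Qp}$ with the adjoint action of $\Gamma_F$ through $\tilde\rho_{y,p}$. It is the subrepresentation of $\End(V_p(A_y))$ that kills the tensors. So it is crystalline, and $D_{\cris}(\mathfrak g_y)$ is the fixed isocrystal $\Lie G_D\otimes_LF_0$ with the filtration induced by $\pi(y)$. The modules $D_{\cris}(\mathfrak g_{x_n})$ are isomorphic to each other by elements of $I(\Qp)$. They are semisimple, because $\Gamma_F$ acts on $\mathfrak g_{x_n}$ through a torus. Lemma \ref{lem:limit} gives $\mathfrak g_x\cong\mathfrak g_{x_1}$. Taking $\Gamma_F$-invariants and using Lemma \ref{lem:stabilizer}, we obtain
\[\dim Z_x=\dim Z_{x_1}.\]

Let $\mathbf O\subset Y_F$ be the orbit of $\pi(x_1)$ under the algebraic group $I_{\Qp}$. The point $\pi(x)$ lies in its Zariski closure. The boundary of $\mathbf O$ consists of orbits of smaller dimension, so the equality above forces $\pi(x)\in\mathbf O(\Qp)$. Orbit maps are smooth in characteristic $0$. Hence every $I(\Qp)$-orbit in $\mathbf O(\Qp)$ is open, and therefore also closed. It follows that $\pi(x)\in O$.
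\end{proof}

\begin{rem}
The admissibility of the limit is essential. If $I(\Qp)/Z_{x_1}(\Qp)$ is not compact, then $O$ is not closed in the compact space $\cF(F)$. The proposition says that its boundary misses the image of $\pi$.
\end{rem}

\subsection{Proof of Theorem \ref{thm:closure} and of Theorem \ref{thm:structure} (1), (3)}\label{subsec:proofs}

By Lemmas \ref{lem:reduction} and \ref{lem:good}, we may work in a tube $U$. Special points are toral by Proposition \ref{prop:criterion}. The set of toral points is closed by Proposition \ref{prop:closed}, and the special points are dense in it by Proposition \ref{prop:approximation}. This proves Theorem \ref{thm:closure}.

Let $x\in U(F)$ be toral, and take $\Omega$ as in Lemma \ref{lem:period} (2). By Proposition \ref{prop:closed} we may shrink $\Omega$ so that $\pi$ maps all its toral points into $O=I(\Qp)\pi(x)$. Conversely, a point with image in $O$ is toral by Proposition \ref{prop:criterion} (1). So $\pi$ identifies the toral points of $\Omega$ with $O\cap\pi(\Omega)$. Now $O$ is a locally closed $\Qp$-analytic submanifold of $\cF(F)$ of dimension $\dim I-\dim Z_x$. Lemmas \ref{lem:period} (2) and \ref{lem:stabilizer} give Theorem \ref{thm:structure} (1).

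For (3), let $\mathcal I$ be the closure of $I(\Q)$ in $I(\Qp)$. The group $I$ is unirational over $\Q$, and a dominant rational map from an affine space is submersive at some $\Qp$-point. So $\mathcal I$ has interior points, and it is an open subgroup. Shrink $\Omega$ so that $O\cap\pi(\Omega)\subset\mathcal I\pi(x)$.

Let $y,y'\in\Omega$ be toral. There are $i_n\in I(\Q)$ with $i_n\pi(y)\to\pi(y')$. For large $n$ there are then $F$-rational points $y_n\in\Omega$ with $\pi(y_n)=i_n\pi(y)$, and $y_n\to y'$. By Theorem \ref{thm:input} (3) and (1), $i_n$ lifts to a quasi-isogeny $A_y\to A_{y_n}$ that respects the de Rham tensors. Write $y=[h,a]$ and $y_n=[h_n,a_n]$ over $\C$. On Betti homology this quasi-isogeny is an element of $G(\Q)$ carrying $h$ to $h_n$. So $y_n=[h,a_n']$ for some $a'_n\in G(\A_f)$, that is, $y_n$ lies in the Hecke orbit of $y$. \qed

\section{Isolated and non-isolated special points}

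\subsection{Proof of Theorem \ref{thm:structure} (2)}\label{subsec:roots}

Let $x=[h,a]\in U(F)$ be special, with $T$ and $\mu$ as in the statement. As in the proof of Proposition \ref{prop:criterion}, we view $T$ as a maximal torus of $I$. It contains the central element $\gamma$. The de Rham homology of $A_x$ over $\Qb$ becomes $V_\C$ over $\C$ and $D\otimes_L\Qpb$ over $\Qpb$, compatibly with $T$, the tensors and the filtration. So $T$ has the same weights on $V$ and $D$, and the same roots in $G$ and $G_D$. The subspace $\pi(x)$ is the sum of the weight spaces with $\langle\chi,\mu\rangle=0$.

We first claim that
\begin{equation}\label{eq:slopes}
v_p(\chi(\gamma))=r\langle\chi,\bar\mu\rangle\qquad\text{for all }\chi\in X^\ast(T).
\end{equation}
This is the Shimura--Taniyama formula, and it can be seen as follows. A $\Gamma_{\Qp}$-orbit $\mathfrak o$ of weights of $V$, each of multiplicity $m$, cuts out a direct summand of $D_{\cris}(V_p(A_x))$. Its Newton number is $-\frac mr\sum_{\chi\in\mathfrak o}v_p(\chi(\gamma))$ and its Hodge number is $-m\sum_{\chi\in\mathfrak o}\langle\chi,\mu\rangle$. These are equal by admissibility, and $v_p(\chi(\gamma))$ is constant on $\mathfrak o$. This proves \eqref{eq:slopes} for the weights of $V$, which generate $X^\ast(T)$.

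By \eqref{eq:centralizer}, a root $\alpha$ of $G$ is a root of $I$ if and only if $\alpha(\gamma)=1$. By our choice of $q$, this holds if and only if $\alpha(\gamma)$ is a root of unity. Now $\alpha(\gamma)$ is a quotient of two Weil $q$-numbers, so it has absolute value $1$ at every place not above $p$. By Kronecker's theorem it is a root of unity exactly when all its conjugates $(\tau\alpha)(\gamma)$, $\tau\in\Gamma_\Q$, have $p$-adic valuation zero. In view of \eqref{eq:slopes}, the roots of $I$ are the $\alpha$ with
\[\langle\tau\alpha,\bar\mu\rangle=0\quad\text{for all }\tau\in\Gamma_\Q.\]

Next, $\Lie Z_x$ consists of the elements of $\Lie I_{\Qp}$ that preserve $\pi(x)$. It contains $\Lie T_{\Qp}$ and is stable under $T$. So it is the sum of $\Lie T_{\Qp}$ and some of the spaces $\mathfrak i_{\mathfrak o}$, where $\mathfrak o$ is a $\Gamma_{\Qp}$-orbit of roots of $I$ and $\mathfrak i_{\mathfrak o}$ is the $\Qp$-form of the sum of the corresponding root spaces. The space $\mathfrak i_{\mathfrak o}$ preserves $\pi(x)$ if and only if its $\Qpb$-span does, that is, if and only if $\langle\alpha,\mu\rangle\leq0$ for all $\alpha\in\mathfrak o$. These integers add up to $|\mathfrak o|\langle\alpha,\bar\mu\rangle=0$. Hence the condition says that they all vanish. Therefore $e(x)=\dim I-\dim Z_x$ is the number of roots given in the statement.

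Finally, by Theorem \ref{thm:closure}, $x$ is isolated among special points if and only if it is isolated among toral points. By Theorem \ref{thm:structure} (1), this happens if and only if $e(x)=0$. \qed

\begin{rem}
For the modular curve, the formula gives $e(x)=0$ if $p$ splits in the CM field and $e(x)=2$ otherwise. We thus recover the criterion for isolation in \cite[\S1.1]{HMR}.
\end{rem}

\subsection{Proof of Theorem \ref{thm:applications}}\label{subsec:applications}

(1) Here $(G,X)$ is any datum of abelian type. Let $[h_0,a]$ be a point of the given component. Choose a maximal torus of $G_\R$ through which $h_0$ factors, and an elliptic maximal torus of $G_{\Qp}$, which exists by \cite[Thm.~6.21]{PR}. Apply Lemma \ref{lem:tori} to $G$ and these two tori. We obtain a special point $x=[h,a]$ in the same component, with $h$ factoring through a maximal torus $T$ that is elliptic at $p$. Then $\bar\mu$ is central. There are $2\dim X$ roots with $\langle\alpha,\mu\rangle\neq0$, so $e(x)\geq2\dim X>0$.

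We claim that, near $x$, the toral points lying on a given proper closed subvariety are nowhere dense among all toral points. This is a local statement, so the maps of Lemma \ref{lem:reduction} reduce it to the Hodge type case. There, every root of $G$ is a root of $I$, so $I\otimes_\Q L=G_D$. Let $y$ be a toral point near $x$, and $f$ a non-zero analytic germ at $y$. The orbit map of $G_D$ through $\pi(y)$ is a submersion onto $\cF$. Hence $u\mapsto f(\pi^{-1}(u\pi(y)))$ is a non-zero analytic germ on $G_D$ at $1$. In local coordinates on $I$ defined over $\Qp$ it is a non-zero power series, so it does not vanish on any neighbourhood of $1$ in $I(\Qp)$. This proves the claim. There are countably many subvarieties over $\Qb$, and Baire's theorem finishes the proof.

(2) Put $B=\End^0(A_0)$, and let $B^-$ be the space of elements that are skew for the Rosati involution. In the Siegel case $\Lie I=\Q\oplus B^-$. The point is isolated if and only if $Z_x=I_{\Qp}$. By Theorem \ref{thm:input} (3), this means that $B^-\subset\End^0(A)$. It remains to see that $B^-$ generates $B$ as an algebra. The involution is positive, so it preserves each simple factor of $B$. By Tate's theorem \cite{Ta}, such a factor either has a CM field as its centre or is a matrix algebra over a definite quaternion algebra over $\Q$. In the first case, every symmetric element is the product of a central skew element and a skew element. In the second case, the skew elements are a form of $\mathfrak{sp}_{2n}\subset M_{2n}$, which acts irreducibly and so generates $M_{2n}$.

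At a toral point we have $h_p(x)\geq g$ and $h_l(x)\leq2g^2+g$, so $e(x)\leq2g^2$. To attain this bound, choose a CM field $M$ of degree $2g$ in which $p$ is inert. Index its embeddings $\chi_j$ into $\Qpb$ by $j\in\Z/2g$, so that Frobenius acts by $j\mapsto j+1$. Complex conjugation is then $j\mapsto j+g$, and $\Phi=\{0,\dots,g-1\}$ is a CM type. Take a CM point of type $(M,\Phi)$. We have $\langle\chi_j,\bar\mu\rangle=1/2$ for all $j$, so $\bar\mu$ is central. Each of the $2g^2$ roots has the form $\chi_j-\chi_k$ with $j\neq k$, and some translate of $\Phi$ contains exactly one of $j$ and $k$. So all roots are counted in Theorem \ref{thm:structure} (2).

(3) Take a supersingular elliptic curve over $\F_{p^2}$ with Frobenius endomorphism $-p$, and let $A_0$ be its $g$-th power with the product polarization. Since $-p\equiv1\bmod(p+1)$, any level structure on $A_0$ defines a point $x_0\in\sS(\F_{p^2})$. We may take $q=p^2$ and $F_1=L=\Q_{p^2}$. The set $U(L)$ is open in $S(L)$, and it is non-empty because $\sS$ is smooth. By Proposition \ref{prop:approximation}, it suffices to show that every $x\in U(L)$ is toral.

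Put $W=\pi(x)\subset D$. As $\varphi^2=-p^{-1}$, the subspace $W\cap\varphi W$ is a sub-isocrystal of slope $-1/2$ with Hodge number $0$. Weak admissibility forces it to be zero, so $D=W\oplus\varphi W$. Any $L$-linear endomorphism $u$ of $W$ now extends, by $\varphi u\varphi^{-1}$ on $\varphi W$, to an endomorphism of the filtered $\varphi$-module $D$. Thus $M_g(L)$ acts on the $2g$-dimensional space $V_p(A_x)$ and commutes with $\Gamma_L$. The commutant of $M_g(L)$ is $L$, so $\Gamma_L$ acts through $L^\times$. The Zariski closure of its image is then of multiplicative type, and $x$ is toral. \qed

\end{document}
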